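# Trivalent Graph Isomorphism is in Subpolynomial Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Isomorphism of planar graphs, and of graphs of bounded genus or treewidth, can be decided in log-space. For graphs of bounded valence the known polynomial-time algorithms are highly sequential, already for valence three. We show that trivalent graphs can be canonized in deterministic space $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$. The same bound holds for parallel time with quasi-polynomially many processors. For every $\varepsilon>0$, parallel time $n^{\varepsilon}$ is reached with polynomially many. Hence trivalent graph isomorphism is not $\mathsf P$-complete unless all of $\mathsf P$ can be solved in subpolynomial space.

The result rests on a general theorem: within the same bounds one can canonize a vector, and compute its stabilizer, under any $p$-group of matrices over $\mathbb F_p$. This also gives set stabilizers, intersections and centralizers in nilpotent permutation groups.

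The sequential algorithm descends a flag of subspaces one layer at a time. We cut the flag into a few wide windows and show that a whole window can be crossed at once when a certain affine group is normalized. This normalization is a smaller instance of the original problem, and one instance serves all windows.

## 1 Introduction

The graph isomorphism problem GI can be solved in quasi-polynomial time [Bab16] and is hard for $\mathsf{DET}$ [Tor04]. It is not known to be hard for $\mathsf P$. This leaves open whether isomorphism testing has an inherently sequential core, or whether it can always be done in small space and small parallel time.

For several graph classes the answer is known. Lindell [Lin92] canonized trees in log-space. Datta, Limaye, Nimbhorkar, Thierauf and Wagner [DLN+09] did the same for planar graphs and asked for extensions to other important classes. Log-space algorithms followed for $K_{3,3}$-minor-free and $K_5$-minor-free graphs [DNTW09], bounded genus [EK14] and bounded treewidth [ES17]. Graphs of bounded rank-width can be canonized in $\mathsf{NC}$ [LRS24]. These results rely on embeddings or on decompositions along small cuts.

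Graphs of bounded valence have neither. The trivalent graphs include expanders and the graphs of Cai, Fürer and Immerman [CFI92]. Luks [Luk82] put their isomorphism problem into $\mathsf P$ by reducing it to set stabilizers in permutation 2-groups. Canonical forms were obtained in [BL83, FSS83].

Much of permutation group theory was parallelized soon afterwards. Membership, normal closures and pointwise stabilizers are in $\mathsf{NC}$ [LM88, BLS87], and so is GI for bounded color classes [Luk86]. Set stabilizers in 2-groups resisted, because each recursive call of Luks's algorithm needs the result of the previous one. Recent parallel work on his method treats graphs with logarithmically many vertices [Lev26]. We are not aware of any earlier subpolynomial bound on the space or parallel time of trivalent graph isomorphism. We prove such a bound.

**Theorem 1.1.** *Let $1\le\kappa\le\log n$ be an integer. A canonical labeling of an $n$-vertex graph of maximum degree at most three can be computed by uniform circuits of*
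$$\text{size } n^{O(\kappa)}\quad\text{and depth } n^{1/\kappa}(\log n)^{O(\kappa)},$$
*and deterministically in space $n^{1/\kappa}(\log n)^{O(\kappa)}$.*

For $\kappa=\lceil\sqrt{\log n/\log\log n}\,\rceil$, depth and space are $2^{O(\sqrt{\log n\log\log n})}$, and the size is $n^{O(\sqrt{\log n})}$. For constant $\kappa$ the size is polynomial. Since the polynomial blow-up of a reduction is absorbed by these bounds, we get the following consequence.

**Corollary 1.2.** *If trivalent graph isomorphism is $\mathsf P$-hard under log-space reductions, then $\mathsf P\subseteq\mathsf{DSPACE}(n^{o(1)})$, and every problem in $\mathsf P$ has polynomial-size circuits of depth $O(n^\varepsilon)$ for every $\varepsilon>0$.*

The main work is a theorem about matrix groups.

**Theorem 1.3.** *Let $p\le n$ be a prime. Given at most $n$ generators of a $p$-group $G\le \mathrm{GL}_N(\mathbb F_p)$ with $N\le n$, and a vector $v$, one can compute within the bounds of Theorem 1.1 a canonical representative $gv$ of the orbit $Gv$, the element $g$, and generators of the stabilizer of $gv$.*

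Polynomial-time algorithms for such stabilizers are due to Luks [Luk92]. See [ELO02] for sequential canonical forms under unipotent groups.

The proof has four parts.

1. Decompose a unipotent group into logarithmically many linear layers. This gives kernels and preimages in $\mathsf{NC}$, by the technique of Luks and McKenzie [LM88] (Section 3).
2. Reduce the canonization of a subgroup under conjugation to logarithmically many canonizations of vectors. We encode complements by derivations, as sequential normalizer algorithms do [GS90] (Section 4).
3. Reduce the canonization of a vector to logarithmically many canonizations of subgroups that act on a much shorter flag. This is the main new step (Section 5).
4. Canonize the balls of a trivalent graph, doubling the radius in each round. This replaces the layer-by-layer reduction of [Luk82, BL83] (Section 6).

Part 3 starts from a simple observation. If a group of affine maps is normalized by its own linear parts, then the orbit of the origin is a subspace. This is a finite analogue of the classical linearity of the fibers of the Gauss map [GH79]. The difficulty is that the affine groups we want to normalize become known only once the problem is solved. We break this circle by working upwards through a normal series. Normalizing the affine groups of one term makes those of the next term computable.

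## 2 Preliminaries

A graph is *trivalent* if it is simple and has maximum degree at most three. An *arc* is an ordered pair of adjacent vertices. A *canonical labeling* numbers the vertices so that the numbered graph depends only on the isomorphism type of the input.

**Steps.** A *step* applies a fixed function from uniform $\mathsf{NC}$ to the current state of an algorithm. The state includes the recursion stack. A constant number of steps counts as one, and independent computations run side by side.

An algorithm with $s$ steps and states of at most $S$ bits yields uniform circuits of size $sS^{O(1)}$ and depth $s\log^{O(1)}S$. It also runs in space $s\log^{O(1)}S$, because each bit of a state can be recomputed from the previous state on demand.

All vector spaces are over $\mathbb F=\mathbb F_p$, with $p$ bounded by the input length. One step suffices for iterated matrix products, solving linear systems, selecting a basis from a list, and reduced row echelon forms [BGH82, Mul87]. We give subspaces and their quotients the bases determined by reduced echelon forms. Thus coordinates depend only on the spaces themselves.

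**Unipotent groups.** Groups are given by generators, and we write $\ell(G)=\log_p|G|$. The *flag* of a $p$-group $G\le\mathrm{GL}(V)$ is
$$V^0=V,\qquad V^{k+1}=\mathrm{span}\{(g-1)u : g\in G,\ u\in V^k\}.$$
The least $L$ with $V^L=0$ is the *length* of $V$. We have $L\le\dim V$ and $\ell(G)\le(\dim V)^2$. For $b\ge1$ let
$$J_b=\{x\in\mathrm{End}(V): xV^k\subseteq V^{k+b}\text{ for all }k\},\qquad U_b=1+J_b .$$
Then $G\le U_1$, $[U_a,U_b]\le U_{a+b}$, and $U_b=1$ for $b\ge L$. If $b<b'\le2b$, the map $g\mapsto g-1$ identifies $U_b/U_{b'}$ with the vector space $J_b/J_{b'}$. The group $U_1$ acts linearly on it by conjugation.

**Definition 2.1.** To *canonize* an object $x$ under a group $G$ is to compute $g\in G$ and generators of the stabilizer $G_{gx}$, such that $gx$ depends only on the set $G$ and the orbit $Gx$.

Numerical parameters of our algorithms are fixed in advance, and the result may depend on them.

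During a canonization, we call data *canonical* if they depend only on the input group and the orbit of the input object. Our algorithms maintain a *current pair* $(Y,x)$. Here $Y\le G$, and $x$ is the image of the input object under a known element of $G$. We require that $Y$ and the orbit $Yx$ are canonical, and that $G_x\le Y$. The input is a current pair. Once $Y$ fixes $x$, the canonization is complete.

**Lemma 2.2.** *Let $(Y,x)$ be a current pair, and let $f$ be a canonical $Y$-equivariant map defined on $Yx$. Canonize $f(x)$ under $Y$, obtaining $g$ and $Y'=Y_{f(gx)}$. Then $(Y',gx)$ is a current pair.*

**Proof.** The orbit of $f(x)$ is canonical, hence so are $f(gx)$ and $Y'$. The orbit $Y'gx$ equals $\{x'\in Yx: f(x')=f(gx)\}$, so it is canonical too. Finally, $G_{gx}=gG_xg^{-1}$ lies in $Y$ and therefore fixes $f(gx)$. ∎

We call this operation *reducing along $f$*.

## 3 Decomposition of Unipotent Groups

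This section collects the operations that take a single step. The methods are those of [LM88]. We include proofs because we need them for matrix groups and in canonical form.

**Lemma 3.1.** *Given matrices and vectors, one step computes the smallest subspace that contains the vectors and is closed under the matrices. The basis found consists of vectors $wu$, where $u$ is a given vector and $w$ is a product of the given matrices. If the matrices represent given group elements, we also obtain an element represented by $w$.*

**Proof.** In dimension $N$, the span of the products of length at most $k$ is stable from $k=N^2$ on. Given a basis of such products for $k$, we get one for $2k$ by multiplying all pairs and selecting a basis. The group elements are multiplied alongside. ∎

The same doubling computes the flag of $G$, since $V^k$ is the sum of the images of all $k$-fold products of matrices $g-1$ with $g$ a generator.

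**Lemma 3.2.** *Let $G$ be a $p$-group of matrices, and let $U_b$ refer to the flag of some $p$-group containing $G$. Each of the following takes one step.*

*(a) Given $b$, compute $G\cap U_b$, and elements $c_1,\dots,c_k\in G$ such that every $g\in G$ has a unique expression*
$$g=c_1^{e_1}\cdots c_k^{e_k}\,m,\qquad 0\le e_i<p,\quad m\in G\cap U_b.$$
*The $c_i$ depend only on $G$, the flag and $b$. The expression of a given $g$ can be computed.*

*(b) Given a representation $\theta$ of $G$ over $\mathbb F$ by the images of the generators, evaluate $\theta$, compute its kernel, and compute preimages of elements and subgroups of $\theta(G)$.*

**Proof.** We may assume $b\le L$. Choose by a fixed rule $1=b_0<\dots<b_r=L$ containing $b$, with $b_{s+1}\le 2b_s$ and $r=O(\log L)$. Put $G_s=G\cap U_{b_s}$, and let $\Lambda_s$ be the image of $G_s$ in $J_{b_s}/J_{b_{s+1}}$. We construct sets $X_s$ whose normal closure in $G$ is $G_s$. The generators of $G$ form $X_0$.

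Given $X_s$, the space $\Lambda_s$ is the $G$-submodule generated by the images of $X_s$. Lemma 3.1 gives $y_1,\dots,y_q\in G_s$ whose images form a basis of it. For $z\in G_s$, linear algebra finds the unique exponents for which the *residue* $(y_1^{e_1}\cdots y_q^{e_q})^{-1}z$ lies in $G_{s+1}$. Let $X_{s+1}$ consist of the residues of

- the elements of $X_s$,
- all $y_i^p$ and $[y_i,y_j]$, and
- all $gy_ig^{-1}$ with $g$ a generator of $G$.

Let $Z\le G_{s+1}$ be the normal closure of $X_{s+1}$. Modulo $Z$, the $y_i$ generate a normal subgroup of order at most $p^q$ that contains $X_s$. This subgroup is therefore $G_s/Z$. As $|G_s:G_{s+1}|=p^q$, we get $Z=G_{s+1}$.

Each layer adds only polynomially many elements, and there are $O(\log L)$ layers. So the construction is in $\mathsf{NC}$. The $y_i$ of the layers from $s$ on generate $G_s$. Taking residues layer by layer expresses any element as an ordered product.

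To remove the dependence on the generators, take the echelon basis of each $\Lambda_s$. The preimages of a basis vector form a coset of $G_{s+1}$, from which we choose one element as follows. Modulo $J_{b_{t+1}}$, a coset $yG_t$ is the affine space $y+y\Lambda_t$. Its lexicographically least point determines a coset of $G_{t+1}$. Repeat this for $t=s+1,\dots,r-1$. The elements chosen for the layers with $b_s<b$ are the $c_i$. This proves (a).

For (b), apply the construction to the group of pairs $(\theta(g),g)$. Use the series that runs first through the layers of the first coordinate and then through those of the second. The elements found in the second part generate the kernel. Taking residues through the first part yields preimages. Exchanging the coordinates evaluates $\theta$. ∎

By (a) with $b=L$, we can always keep at most $\ell(G)$ generators. By (b), a canonization under $\theta(G)$ lifts to one under $G$.

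**Lemma 3.3.** *Let $P$ and $T$ be subgroups of a $p$-group of matrices, where $T$ normalizes $P$. In one step we can*

*(a) write a given element of $PT$ as $xt$ with $x\in P$ and $t\in T$, and*

*(b) compute $Q\cap T$ for a given group $Q$ with $P\le Q\le PT$.*

**Proof.** The pairs $(xt,t)$ with $x\in P$ and $t\in T$ form a group, generated by the pairs $(x,1)$ and $(t,t)$. Apply Lemma 3.2(b) to its first projection. A preimage of an element gives (a). Since $P\le Q$, the preimage of $Q$ consists of the pairs with $t\in Q$. Its second projection is $Q\cap T$. ∎

## 4 Canonization of Subgroups

In this section we reduce the canonization of subgroups to that of vectors. The length grows by at most a factor of three.

**Lemma 4.1.** *Let $T,K\le\mathrm{GL}(V)$ generate a $p$-group $\Gamma$ under which $V$ has length at most $W+1$, where $W\ge1$. Then $K$ can be canonized under conjugation by $T$ in $\lceil\log W\rceil$ rounds. Each round consists of $O(1)$ steps and the canonization of one vector. That vector lies in a module for a subgroup of $T$, of length at most $3(W-1)$ and dimension at most $W+\ell(K)\ell(\Gamma)$.*

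**Proof.** The group $\Gamma$ does not change when $K$ is conjugated by an element of $T$. So $\Gamma$, its flag and the groups $\Gamma_x=\Gamma\cap U_x$ are canonical. We keep them fixed, and write $(T,K)$ for the current pair. Define
$$K[a,b]=(K\cap\Gamma_a)\,\Gamma_b .$$
Let $\nu=\lceil\log W\rceil$, so that $\Gamma_{1+2^\nu}=1$. For $h=1,2,4,\dots,2^\nu$, cut $[1,1+2^\nu]$ into consecutive *$h$-intervals* $[a,a+h]$. We establish in turn the condition

> $I(h)$: $T$ normalizes $K[a,a+h]$ for every $h$-interval.

Condition $I(1)$ holds because $[\Gamma,\Gamma_a]\le\Gamma_{a+1}$. Condition $I(2^\nu)$ says that $T$ normalizes $K$, which completes the canonization. It remains to pass from $I(h)$ to $I(2h)$ in one round. Here $h\le 2^{\nu-1}\le W-1$.

**Encoding by a vector.** Fix a $2h$-interval $[a,a+2h]$. By $I(h)$, the groups
$$\widehat E=K[a,a+h]\quad\text{and}\quad D=K[a+h,a+2h]$$
are the same for all $T$-conjugates of $K$. Hence they are canonical. The group $\Gamma_{a+h}/\Gamma_{a+2h}$ is elementary abelian, so $D$ is normal in $\widehat E$. Put
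$$E=\widehat E/D,\qquad M=\Gamma_{a+h}/D,\qquad C=K[a,a+2h]/D .$$
Then $M$ is an elementary abelian normal subgroup of $E$, which we write additively. The group $C$ is a complement to $M$, because $K[a,a+2h]\cap\Gamma_{a+h}=D$. Both $E$ and $T$ act on $M$ by conjugation.

Let $Z$ be the vector space of maps $d:E\to M$ that satisfy
$$d(ee')=d(e)+e\cdot d(e')$$
and whose restriction to $M$ is a scalar multiple of the identity. The group $T$ acts linearly on $Z$ by $(td)(e)=t\cdot d(t^{-1}et)$.

Define $d_C\in Z$ by $d_C(mc)=m$ for $m\in M$ and $c\in C$. Then $C$ is the zero set of $d_C$, and $td_C=d_{tCt^{-1}}$. Thus $t$ fixes $d_C$ exactly when it normalizes $K[a,a+2h]$.

**The length of $Z$.** For $x\ge a$, let $E_x$ be the image of $\widehat E\cap\Gamma_x$ in $E$. Let $M_y$ be the image of $\Gamma_y$ in $M$ if $y\ge a+h$, and let $M_y=M$ otherwise. Define
$$Z^b=\{d\in Z: d(E_x)\subseteq M_{x+b}\text{ for all }x\ge a\}.$$
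We have $Z^{-h}=Z$ because $E_{a+2h}=1$, and $Z^{2h}=0$ because $M_{a+2h}=0$.

Let $d\in Z^b$, $t\in T$ and $e\in E_x$. Then $t^{-1}et=ee'$ with $e'\in E_{x+1}$, and so
$$(td-d)(e)=(t-1)\,d(e)+t\cdot\big(e\cdot d(e')\big)\in M_{x+b+1}.$$
Hence $(t-1)Z^b\subseteq Z^{b+1}$, and $Z$ has length at most $3h$.

**Coordinates.** Apply Lemma 3.2(a) to $\widehat E$ with $b=a+h$. This gives canonical elements $c_1,\dots,c_k$ with $k\le\ell(K)$. Represent $d\in Z$ by its scalar on $M$ and the values $d(c_1),\dots,d(c_k)$.

Any $e\in\widehat E$ can be expressed as $c_1^{e_1}\cdots c_k^{e_k}m$. The product rule then gives $d(e)$ as an explicit linear function of the coordinates of $d$. So the coordinates determine $d$. Taking $e=t^{-1}c_it$, we also obtain, for each generator $t$ of $T$, a matrix that sends the coordinates of $d$ to those of $td$.

The coordinates of $d_C$ are found by factoring each $c_i$ in $\Gamma_{a+h}(K\cap\Gamma_a)$, using Lemma 3.3(a). Lemma 3.1 then computes the submodule generated by $d_C$. It is spanned by the orbit of $d_C$, so it is canonical. Its dimension is at most $1+\ell(K)\dim M$.

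**The round.** Take the direct sum of these submodules over all $2h$-intervals. There are fewer than $W$ intervals, and the dimensions of their spaces $M$ add up to at most $\ell(\Gamma)$. This gives the stated bounds. Reduce along the map that sends $K$ to the tuple of the vectors $d_C$. Afterwards $I(2h)$ holds. ∎

## 5 Canonization of Vectors

In this section we prove Theorem 1.3. Let $G\le\mathrm{GL}(V)$ be a $p$-group, let $L$ be the length of $V$, and let $v\in V$. The groups $U_b$ refer to the flag of $G$.

### 5.1 Overview of the Sequential Algorithm

Suppose we know the stabilizer of $v$ modulo $V^k$. On this group, $g\mapsto gv-v$ is a homomorphism into $V^k/V^{k+1}$. Its kernel is the stabilizer of $v$ modulo $V^{k+1}$. This computes $G_v$ in $L$ steps. However, $L$ can be as large as $\dim V$, even for permutation matrices.

We will advance by $W$ layers at a time. The map $g\mapsto gv-v$ is then no longer a homomorphism into a vector space. It only defines an affine action. We first shrink the group until all these affine actions are easy to handle.

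### 5.2 Windows and Profiles

Fix an integer parameter $R$, and put $W=\lceil L/R\rceil$ and $V_j=V^{jW}$. Thus $V_0=V$ and $V_R=0$. The *windows* are the quotients $A_j=V_j/V_{j+1}$ for $0\le j<R$. Let $\pi$ be the representation of $G$ on
$$A=A_0\oplus\dots\oplus A_{R-1}.$$
This module has length at most $W$.

We write $(c,t)$ for the affine map $z\mapsto c+tz$ of $A$, and identify $t$ with $(0,t)$. We call $c$ the *translation part*. The $p$-group $A\rtimes\pi(G)$ acts faithfully on $A\oplus\mathbb F$ by $(c,t)(z,\mu)=(tz+\mu c,\mu)$. This module has length at most $W+1$.

For $X\le G$ let
$$X^{(j)}=\{g\in X: gv-v\in V_j\}.$$
So $X^{(0)}=X$ and $X^{(R)}=X_v$. Since $ghv-v=(gv-v)+g(hv-v)$, the map
$$\alpha_j(g)=\big(gv-v+V_{j+1},\ \pi(g)\big)$$
is a homomorphism from $G^{(j)}$ to $A\rtimes\pi(G)$. An element $g\in X^{(j)}$ lies in $X^{(j+1)}$ exactly when $\alpha_j(g)$ has translation part zero.

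**Definition 5.1.** The $j$-th *profile* of $X$ at $v$ is the group $P_j(X,v)=\alpha_j(X^{(j)})$. A normal subgroup $X$ of $Y\le G$ is *flat in $Y$* at $v$ if $\pi(Y)$ normalizes $P_j(X,v)$ for all $j<R$.

We omit $v$ when it is clear. A profile records the translation in one window, but the linear action on all windows. This is what makes Lemma 5.3 below true.

**Lemma 5.2.** *If $g\in G$ normalizes $X$, then $P_j(X,gv)=\pi(g)P_j(X,v)\pi(g)^{-1}$. In particular, if $X$ is flat in $Y$ at $v$, then it is flat in $Y$ at every vector of $Yv$.*

**Proof.** For $x\in X$ we have $(gxg^{-1})gv-gv=g(xv-v)$. Conjugation by $\pi(g)$ sends $(c,t)$ to $(\pi(g)c,\ \pi(g)t\pi(g)^{-1})$. ∎

Passing to the normalizer of the profiles shrinks $X$, and so it changes the profiles. The next lemma shows that no second attempt is needed.

**Lemma 5.3.** *Let $X$ be normal in $Y$, and let $Y'$ consist of all $g\in Y$ such that $\pi(g)$ normalizes every $P_j(X)$. Then $X\cap Y'$ is flat in $Y'$.*

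**Proof.** Put $T'=\pi(Y')$. Membership of $g\in Y$ in $Y'$ depends only on $\pi(g)$. Therefore
$$P_j(X\cap Y')=P_j(X)\cap(A\rtimes T').$$
Both groups on the right are normalized by $T'$. ∎

Flatness lets us cross a window in one step, even for a group that is larger by an abelian quotient.

**Lemma 5.4.** *Let $X$ be flat in $Y$, with $Y/X$ abelian. Then the set $O$ of translation parts of $P_j(X)$ is a subspace of $A_j$. Given $X^{(j)}$ and $Y^{(j)}$, one step computes*

*(a) the space $O$ and, for a given $c\in O$, an element $g\in X^{(j)}$ such that $\alpha_j(g)$ has translation part $c$, and*

*(b) the group $Y^{(j+1)}$.*

**Proof.** Write $P=P_j(X)$, $Q=P_j(Y)$ and $T=\pi(Y^{(j)})$. The linear parts of $Q$ form the group $T$, and $T$ normalizes $P$. Hence $O$ is $T$-invariant.

Let $(c,t)\in P$ and $c'\in O$. Then $t^{-1}c'\in O$, so $P$ contains some $(t^{-1}c',t')$. The product $(c,t)(t^{-1}c',t')$ has translation part $c+c'$. Thus $O$ is closed under addition, and it is a subspace. It is the $T$-submodule generated by the translation parts of the generators of $P$, so Lemma 3.1 computes it.

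For $c\in O$, the translation $(c,1)$ lies in $PT$. Lemma 3.3(a) factors it and yields an element $(c,t)\in P$. Lemma 3.2(b) lifts this element to $X^{(j)}$. This proves (a).

For (b), let $Q$ act on $(A\oplus\mathbb F)/O$. The stabilizer of the vector $z=(0,1)+O$ is
$$Q_1=\{(c,t)\in Q: c\in O\}.$$
It contains $P$. Since $Q/P$ is abelian, $Q_1$ is normal in $Q$. So $Q_1$ fixes every vector in the orbit of $z$, and it equals the kernel of $Q$ on the submodule generated by $z$. Lemmas 3.1 and 3.2(b) compute this kernel.

For each $(c,t)\in Q_1$ there is some $(c,s)\in P$, and $(c,t)=(c,s)(0,s^{-1}t)$. Thus $P\le Q_1\le PT$, and Lemma 3.3(b) computes $Q_1\cap T$. This is the group of all elements of $Q$ with translation part zero. Its preimage in $Y^{(j)}$ is $Y^{(j+1)}$. ∎

### 5.3 The Canon of a Vector

Let $\lambda=\lceil\log L\rceil$. The algorithm starts with the current pair $(Y,v)=(G,v)$.

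> **Algorithm 1: canonization of a vector.**
>
> 1. **for** $b=2^{\lambda-1},\dots,4,2,1$ **do**
>    - (a) Put $X=Y\cap U_b$. Compute $X^{(0)},\dots,X^{(R-1)}$ one after the other, and the profiles $P_j(X)$.
>    - (b) Put $K=P_0(X)\times\dots\times P_{R-1}(X)$, acting on $(A\oplus\mathbb F)^R$. Let $\pi(Y)$ act diagonally on this space.
>    - (c) Reduce along $v\mapsto K$, using Lemma 4.1 and recursion.
> 2. **for** $j=0,\dots,R-1$ **do**
>    - (a) Move $v$ by an element of $Y^{(j)}$ so that $v+V_{j+1}$ is the lexicographically least point of its $Y^{(j)}$-orbit.
>    - (b) Compute $Y^{(j+1)}$ for the new $v$.
> 3. Output $v$, the product of all elements applied to it, and $Y^{(R)}$.

**Lemma 5.5.** *If the recursive calls are correct, Algorithm 1 canonizes $v$ under $G$. Apart from the uses of Lemma 4.1, it takes $O(R(\lambda+1))$ steps.*

**Proof.** We claim that $Y\cap U_{2b}$ is flat in $Y$ at the start of iteration $b$ of the first loop. Initially this holds because $U_{2^\lambda}=1$.

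Assume the claim for $b$. Then $Y\cap U_{2b}$ is also flat in $X=Y\cap U_b$, and the quotient is abelian. Given $X^{(j)}$, Lemma 3.2(a) computes
$$(Y\cap U_{2b})^{(j)}=X^{(j)}\cap U_{2b},$$
and Lemma 5.4(b) computes $X^{(j+1)}$. So line 1(a) takes $O(R)$ steps.

The group $X$ is canonical and normal in $Y$. By Lemma 5.2, the map $v\mapsto K$ is canonical and $Y$-equivariant. The groups $K$ and $\pi(Y)$ lie in $(A\rtimes\pi(G))^R$, under which $(A\oplus\mathbb F)^R$ has length at most $W+1$. Hence Lemmas 4.1 and 2.2 apply in line 1(c).

The new group $Y'$ consists of the elements of $Y$ whose images under $\pi$ normalize all profiles of $X$ at the new vector. By Lemma 5.3, the group $X\cap Y'=Y'\cap U_b$ is flat in $Y'$. This is the claim for the next iteration.

After the iteration $b=1$, the group $Y$ is flat in itself. By Lemma 5.2, this remains true while $v$ moves within $Yv$. In iteration $j$ of the second loop, the current pair is $(Y^{(j)},v)$. Apply Lemma 5.4 with $X=Y$. The $Y^{(j)}$-orbit of $v+V_{j+1}$ is the affine space $v+O$. So one step finds its least point, an element that moves $v+V_{j+1}$ there, and the stabilizer $Y^{(j+1)}$.

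This is a reduction along $v\mapsto v+V_{j+1}$. At the end, the current group $Y^{(R)}$ fixes $v$. ∎

### 5.4 Complexity of the Algorithm

**Proof of Theorem 1.3.** We may assume $n\ge4$. Use the parameter $R=\lceil3n^{1/\kappa}\rceil$ in all calls.

*Recursion depth.* By Lemma 4.1, a call of length $L$ makes recursive calls of length at most
$$3(W-1)<3L/R\le L/n^{1/\kappa}.$$
So a call at depth $i$ has length at most $n^{1-i/\kappa}$. At depth $\kappa-1$ we have $L\le R$ and $W=1$. Then Lemma 4.1 makes no calls. Correctness follows from Lemma 5.5 by induction.

*Number of steps.* Each call takes $O(R\log n+\log^2n)$ steps of its own and makes $O(\log^2n)$ recursive calls. The total is $n^{1/\kappa}(\log n)^{O(\kappa)}$ steps.

*Size of the state.* The acting group of every call is a homomorphic image of a subgroup of the input group. So it has order at most $p^{n^2}$. In a call of dimension $N'$, the groups passed to Lemma 4.1 satisfy
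$$\ell(K)\le Rn^2,\qquad \ell(\Gamma)\le R(N'+n^2).$$
Since $R\le3n$ and $W\le n$, the recursive calls have dimension at most $n^{O(1)}N'$. Thus all dimensions are $n^{O(\kappa)}$, and so is the size of the state.

The logarithm of the state size is $O(\log^2 n)$. The bounds on circuits and space now follow from Section 2. ∎

**Corollary 5.6.** *For permutation groups on a set $\Omega$ of size $n$, the following can be done within the bounds of Theorem 1.1.*

*(a) Canonize a coloring of $\Omega$ under a $p$-group.*

*(b) Compute set stabilizers and centralizers in a nilpotent group, and the intersection of two nilpotent groups.*

**Proof.** For (a), replace the colors by their ranks $1,\dots,q$. A coloring is then a $0/1$-vector in $\mathbb F_p^{\Omega\times\{1,\dots,q\}}$, on which the group acts by permutation matrices. Apply Theorem 1.3. A polynomial increase of $n$ is absorbed by multiplying $\kappa$ by a constant. The stabilizer of the input is a known conjugate of the stabilizer that is returned.

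For (b), a nilpotent group is the direct product of its Sylow subgroups. These are generated by the $p$-parts of the generators, which can be computed cycle by cycle. Every subgroup is the product of its intersections with the Sylow subgroups. So set stabilizers reduce to (a).

The centralizer of a permutation is the stabilizer of its graph in $\Omega\times\Omega$. The intersection $G\cap H$ is obtained from the stabilizer of the diagonal of $\Omega\times\Omega$ in $G\times H$. ∎

## 6 Canonization of Trivalent Graphs

In this section we reduce the canonization of a trivalent graph to $O(\log n)$ rounds of calls to Corollary 5.6(a). All calls use the same parameters, determined by $n$ and $\kappa$. We need the following standard fact, on which [Luk82] is based.

**Lemma 6.1.** *The automorphisms of a connected trivalent graph that fix a given arc form a 2-group.*

**Proof.** Suppose an automorphism of odd order fixes a vertex and one of its neighbors. It permutes the at most two other neighbors, so it fixes them. By connectivity, it is the identity. ∎

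For an arc $e$, let $B(e,r)$ be the subgraph induced by the vertices within distance $r$ of an end of $e$. We regard it as rooted at $e$, and isomorphisms must preserve roots.

A *system of radius $r$* provides for every arc $e$ a numbering $\sigma_e$ of the vertices of $B(e,r)$, such that the numbered rooted graph $C_e=\sigma_e(B(e,r))$ depends only on the isomorphism type of $B(e,r)$. It also provides generators of $\mathrm{Aut}(C_e)$, which is a 2-group by Lemma 6.1.

Balls of radius 1 have at most six vertices. So a system of radius 1 is found by exhaustive search.

**Lemma 6.2.** *A system of radius $2r$ can be computed from one of radius $r$ by $O(1)$ steps and two rounds of parallel calls. Each call canonizes a coloring under a permutation 2-group of degree $n^{O(1)}$.*

**Proof.** We treat all arcs $e$ in parallel. Let $B=B(e,2r)$. The balls $B(a,r)$, for the arcs $a$ of $B(e,r)$, lie in $B$ and cover its vertices.

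To check invariance, let $\varphi$ be any isomorphism from $B$ to a ball $B'=B(e',2r)$, in the same graph or in another one. Primes denote the objects built for $e'$. The map $\varphi$ sends $B(e,r)$ onto $B(e',r)$, and each $B(a,r)$ onto $B(\varphi a,r)$, because the shortest paths that define these balls stay inside $B$. Hence $C_e=C_{e'}$ and $C_a=C_{\varphi a}$.

*First round.* Give each arc $\sigma_e(a)$ of $C_e$ the color $C_a$. Canonize this coloring under $\mathrm{Aut}(C_e)$. We obtain an element $g$, a coloring $\chi$ and its stabilizer $H_1$. Put $\tau=g\sigma_e$, so that $\chi(\tau a)=C_a$.

The initial colorings for $e$ and $e'$ differ by $\sigma_{e'}\varphi\sigma_e^{-1}\in\mathrm{Aut}(C_e)$. Therefore $\chi=\chi'$ and $H_1=H_1'$.

*Second round.* Consider the lexicographically ordered set
$$\Omega=\{(u,i): u\text{ is an arc of }C_e,\ i\text{ is a vertex of }\chi(u)\}.$$
It has at most $3n^2$ elements. Let $H_2$ consist of the permutations
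$$(u,i)\mapsto(\gamma u,\ \beta_u i),\qquad \gamma\in H_1,\quad \beta_u\in\mathrm{Aut}(\chi(u)).$$
This is a 2-group, and we know generators for it. Both $\Omega$ and $H_2$ are determined by $C_e$ and $\chi$.

Define a map $f$ from $\Omega$ onto the vertices of $B$ by
$$f(u,i)=\sigma_a^{-1}(i),\qquad\text{where } a=\tau^{-1}u .$$
Color each pair $(\omega,\omega')\in\Omega\times\Omega$ with two pieces of information:

- whether $f(\omega)$ and $f(\omega')$ are equal, adjacent, or neither, and
- whether $f(\omega)$ is the first end of $e$, its second end, or neither.

Call this coloring $x$. The isomorphism $\varphi$ defines an element $h_\varphi\in H_2$ by
$$\gamma=\tau'\varphi\tau^{-1},\qquad \beta_{\tau a}=\sigma_{\varphi a}\,\varphi\,\sigma_a^{-1}.$$
Substitution gives $f'h_\varphi=\varphi f$. Thus $h_\varphi$ carries $x$ to $x'$.

Canonize $x$ under $H_2$, obtaining an element $h$ and the coloring $x^*=hx$. Then $x^*$ depends only on the isomorphism type of $B$. Put $f^*=fh^{-1}$, and number the vertices of $B$ in the order in which they first occur as values of $f^*$. The numbered rooted graph can be read off from $x^*$, so it has the required invariance.

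The stabilizer of $x^*$ permutes the fibers of $f^*$ and induces automorphisms of $B$. Conversely, every automorphism $\varphi$ of $B$ is induced by $hh_\varphi h^{-1}$, which fixes $x^*$. So we also obtain generators of the automorphism group. ∎

**Proof of Theorem 1.1.** Apply Lemma 6.2 $\lceil\log n\rceil$ times. Then $B(e,r)$ is the connected component of $e$.

In each component with an edge, choose an arc $e$ with lexicographically least $C_e$, and use the numbering $\sigma_e$. Sort the components by these graphs, number them consecutively, and put the isolated vertices last. Ties do not affect the resulting graph, so this is a canonical labeling.

There are $O(\log n)$ rounds of calls to Corollary 5.6(a), each on a domain of size $n^{O(1)}$. Multiplying $\kappa$ by a constant in these calls gives the stated bounds. ∎

## 7 Conclusion

We have shown that trivalent graphs can be canonized in space and parallel time $2^{O(\sqrt{\log n\log\log n})}$. The same holds for colorings under permutation $p$-groups and for vectors under unipotent matrix groups.

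This does not place these problems in $\mathsf{NC}$ or in polylogarithmic space. The loss comes from the $O(\log^2n)$ calls at each level of the recursion. Nor does it cover valence four or more. The doubling of Section 6 works for any valence, but the groups that arise then involve several primes, and Section 5 needs a unipotent action. Both extensions remain open here.
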